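\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{The Ernst--Brito conjecture for three-dimensional hard spheres\\
with restitution coefficient at least $7/10$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spatially homogeneous Boltzmann equation for freely
cooling hard spheres in $\R^3$. For every restitution coefficient
$0.7\le e<1$, we prove that the homogeneous cooling state is unique,
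and that it attracts every solution of finite energy, in $L^1$ and at
an algebraic rate. The initial density is not assumed to be symmetric,
smooth or close to equilibrium, and the range of $e$ does not depend
on it. The main step is to show that anisotropy disappears faster than
the gas cools. This follows from a dissipation inequality for the
Radon transform, together with explicit lower bounds in Haff's law
that hold in each direction separately.
\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 82C40, 35B40, 35Q20}

\section{Introduction}

The subject of this paper is the long time behavior of a homogeneous
gas of hard spheres that lose energy when they collide. If $f(t,v)$ is
the probability density of the velocity $v\in\R^3$ at time $t$, and
$\varphi$ is a test function, the Boltzmann equation for this gas is
\begin{equation}\label{eq}
\frac{\rm d}{{\rm d}t}\langle f,\varphi\rangle=\langle Q(f,f),\varphi\rangle
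=\frac12\iint\Lambda\varphi(v,w)f(v)f(w)\dd v\dd w\ ,
\end{equation}
where, with $u=v-w$,
$$
\Lambda\varphi(v,w)=\int_{S^2}2|u\cdot n|\,
[\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)]\dd n\ ,
$$
$v'=v-\beta(u\cdot n)n$ and $w'=w+\beta(u\cdot n)n$. Measures on $S^2$
are normalized to have mass one. In terms of the {\em restitution
coefficient} $e<1$, we write throughout
$$
\beta=\frac{1+e}2\ ,\qquad \delta=\frac{1-e}2\ ,\qquad b=1+\delta\ .
$$
Equivalently, collisions occur at the rate $|u|\dd\sigma$,
$\sigma\in S^2$, and result in
\begin{equation}\label{sigma}
v',\,w'=\frac{v+w}2\pm\frac{\delta u+\beta|u|\sigma}2\ .
\end{equation}
As usual $Q(f,f)=Q^+(f,f)-\nu_ff$, where $\nu_f=|\cdot|*f$.

Every initial probability density of finite energy gives rise to a
unique solution with continuous second moment and locally integrable
third moment. All the moments $M_k(t)=\int|v|^kf\dd v$ of this
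solution are locally bounded for $t>0$; see \cite{MMR} and
\cite[Section 1.1]{MM3}. Momentum is conserved, and we always take it
to be zero. Since $\Lambda|v|^2=-\beta\delta|u|^3$, Jensen's inequality
gives $M_2'\le-\sqrt2\beta\delta M_2^{3/2}$, whence the upper bound in
Haff's law:
\begin{equation}\label{haff}
M_1(t)\le M_2(t)^{1/2}\le\frac{\sqrt2}{\beta\delta\,t}\ .
\end{equation}
To see the shape of the distribution as it collapses, one sets
$g(t,v)=t^{-3}f(t,v/t)$, so that
\begin{equation}\label{resc}
t\,\partial_tg+\nabla\cdot(vg)=Q(g,g)\ .
\end{equation}
A {\em homogeneous cooling state} is a stationary solution of
\eqref{resc} that is a probability density with zero mean and finite
third moment. The Ernst--Brito conjecture \cite{EB}, stated for hard
spheres in \cite[Section 5]{MM2}, is that there is only one such state,
and that it attracts all solutions.

For Maxwell models, in which the collision rate is independent of
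$|u|$, the Fourier transform settles the matter. Weak convergence was
proved in \cite{BC,BCT,BiCT}. Carlen, Carrillo and Carvalho \cite{CCC}
obtained strong convergence for small inelasticity, and that
restriction was removed in \cite{FPTT}. These models were introduced as
substitutes for hard spheres, about which much less has been published.
The tails of cooling states were estimated in \cite{BGP}. Mischler and
Mouhot \cite[Theorem 1.1]{MM2} showed that for each $0<e<1$ {\em there
exists a cooling state $G$ in the Schwartz class}. In \cite{MM3} they
proved uniqueness for $e$ close to $1$, and convergence when $1-e$ is
small in terms of the initial datum. Their argument perturbs the elastic
equation, and the thresholds, though constructive, are not evaluated.
In one dimension, uniqueness is known for kernels close to the Maxwell
kernel \cite{ABCLT}. Our main result covers a fixed, explicit interval
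of $e$, and all data.

\begin{thm}\label{main}
Let $0.7\le e<1$. Then $G$ is the only homogeneous cooling state, and it
is radially symmetric. There is $\gamma>0$, depending only on $e$, such
that for every initial probability density with zero mean and finite
energy, and every $k\ge0$,
$$
\int_{\R^3}(1+|v|)^k\,|g(t,v)-G(v)|\dd v\le C\,t^{-\gamma}
\qquad\text{for all }t\ge1\ ,
$$
where $C$ depends on $e$, $k$ and the initial datum. In particular,
$t^2M_2(t)$ has a limit that is the same for all initial data.
\end{thm}

The main difficulty is to exclude the breaking of rotational symmetry.
Collisions reduce anisotropy, the rescaling magnifies it, and there is
no $H$-theorem to decide between the two. We compare the two rates
directly. Let $\bar g$ be the average of $g$ over all rotations.

\begin{thm}\label{iso}
Under the hypotheses of Theorem \ref{main}, for $t\ge1$,
$$
\int_{\R^3}\frac{|\widehat g(t,\xi)-\widehat{\bar g}(t,\xi)|^2}{|\xi|^6}\dd\xi
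\le C\,t^{-1/50}\ .
$$
\end{thm}

We claim no novelty for this norm, which is akin to the Fourier metrics
of the Maxwell theory and to the energy distances of statistics
\cite{SR}. What we need is a quantitative rate at which inelastic
collisions dissipate it. This is found in Section 2. We freeze the
velocity of one partner, so that the collision operator acts diagonally
on homogeneous functions, as in the study of cascades in \cite{BM}. The
resulting rate is the spread of the one-dimensional marginals of $f$.
In Section 3 we bound this spread from below and prove
Theorem~\ref{iso}.

In Section 4 we trap the radial part of the solution between two time
translates of the self-similar solution, and let them close in on each
other. The order that we use is Birnbaum's peakedness \cite{Bi}. The
method is modeled on mass comparison for nonlinear diffusion \cite{V}
and on the stability theory of traveling fronts \cite{FM}. The passage
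from weak to strong convergence by interpolation follows the pattern of
\cite{CGT,CCC}. The appendix contains the kinematic computations behind
the comparison argument.

The conjecture for $e<0.7$ is not settled here. The number $0.7$ comes
from our constants, and we have no reason to think that it marks a
change in behavior. {\em From now on, $0<\delta\le0.15$.}

\section{Dissipation bounds}

Let $\mathcal H$ be the space of $h\in L^1((1+|v|)^4\dd v)$ with zero
mass, momentum and energy. For $h\in\mathcal H$, put
$$
U(n,p)=\int(v\cdot n-p)_+\,h(v)\dd v\ .
$$
Then $U(-n,-p)=U(n,p)$, and we define
$$
\|h\|^2=\int_{S^2}\!\int_0^\infty U^2\dd p\dd n
=\frac12\int_{S^2}\!\int_\R U^2\dd p\dd n\ ,\qquad
\varphi_h(v)=\int_{S^2}\!\int_0^\infty U(n,p)(v\cdot n-p)_+\dd p\dd n\ .
$$
Since $\partial_p^2U$ is the marginal of $h$ in the direction $n$,
$\|h\|^2$ is a constant multiple of $\int|\widehat h|^2|\xi|^{-6}\dd\xi$.
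The function $\varphi_h$ is the variational derivative of
$\frac12\|h\|^2$. This section is devoted to the following inequality.

\begin{thm}\label{diss}
For all $h\in\mathcal H$ and all $w\in\R^3$,
$$
\int\Lambda\varphi_h(v,w)\,h(v)\dd v\le
-\frac3{10}\int_{S^2}\!\int_\R|p-w\cdot n|\,U(n,p)^2\dd p\dd n\ .
$$
\end{thm}

Let $P_l$ be the Legendre polynomials, and set
$$
A_l(s)=\int_0^1x^sP_l(x)\dd x\ ,\qquad
q_l(z)=\int_\delta^1R^{z-1}P_l\Big(\frac{\delta+R^2}{bR}\Big)\dd R\ .
$$
Recall that $A_0=1/(s+1)$, $A_1=1/(s+2)$ and
$A_l=A_{l-2}\,(s-l+2)/(s+l+1)$. When $w=0$, the ratio $R^2=|v'|^2/|v|^2$
is uniformly distributed on $[\delta^2,1]$, and the angle between $v$
and $v'$ has cosine $(\delta+R^2)/(bR)$. Hence, if $Y$ is a spherical
harmonic of degree $l$ and $\re s>0$, the Funk--Hecke formula gives
\begin{equation}\label{mult}
\Lambda(|\cdot|^sY)(v,0)=\lambda_l(s)|v|^{s+1}Y\ ,\qquad
\lambda_l(s)=\frac{2q_l(s+2)}{\beta b}+2\beta^sA_l(s+1)-1\ .
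\end{equation}
In the next two lemmas, $z=3+i\tau$ with $\tau>0$, and $T=\tau^2$.

\begin{lm}\label{qbound}
We have $2|q_l(z)|/(\beta b)\le2.16/|z|$ for all $l$, and
$2|q_l(z)|/(\beta b)\le0.37$ for $l\ge5$.
\end{lm}

\noindent{\bf Proof:} Regard $q=q_l(z)$ as a function of $y>0$, where
$\delta=\ee^{-2y}$. Then
$$
\ee^{zy}q=\int_{-y}^y\ee^{zr}P_l\Big(\frac{\cosh r}{\cosh y}\Big)\dd r\ .
$$
By Legendre's equation, $P_l(\cosh r/\cosh y)$ is annihilated by
$\partial_y^2-\partial_r^2+V$, where $V=l(l+1)/\cosh^2y$, and it equals
$1$ at $r=\pm y$. Therefore
$$
q''+2zq'+Vq=0\ ,\qquad q(0)=0\ ,\qquad q'(0)=2\ .
$$
Note that $-2V\le V'\le0$. With $Z=q'+2zq$, we find
\begin{align*}
(|Z|^2+V|q|^2)'&=(V'-12V)|q|^2\le0\ ,\\
\big(\ee^{12y}(|q'|^2+V|q|^2)\big)'&=(\ee^{12y}V)'\,|q|^2\ .
\end{align*}
We claim that $|zq|^2<E(y):=1+5\ee^{-4y}$ for all $y$. If not, let $y$
be the first point of equality, and write $x=\ee^{-2y}$ and
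$\kappa=V(y)/|z|^2$. The first identity gives $|Z|^2\le4-\kappa E$. In
the second, we use $|q|^2\le E/|z|^2$ on $[0,y]$, integrate by parts,
and use $V(r)\le V(y)\ee^{2(y-r)}$. This gives
$$
|q'|^2\le4x^6+\frac1{|z|^2}\int_0^y\ee^{-12(y-r)}V(r)|E'(r)|\dd r
\le4x^6+\frac23\kappa(E-1)\ .
$$
Since $2zq=Z-q'$, the Schwarz inequality yields
$$
\sqrt E-\sqrt{1+2(E-1)/(3E)}\le x^3\ .
$$
The sum of these two square roots is at most $3.7$. Multiplying by it,
and inserting $E=1+5x^2$, we obtain $\frac53+25x^2\le3.7x+18.5x^3$.
This is false for $0<x\le1$, which proves the claim. The first bound
follows, because $2\sqrt{1+5\delta^2}/(1-\delta^2)\le2.16$.

For the second, we use Bernstein's inequality in the sharp form
$\sin\theta\,P_l(\cos\theta)^2\le2/(\pi(l+\frac12))$, see \cite{L}. If
$R^2=r+\delta^2(1-r)$ and $\cos\theta=(\delta+R^2)/(bR)$, then
$\sin\theta=\beta\sqrt{r(1-r)}/R$. Thus for $l\ge5$,
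$$
\frac{2|q_l|}{\beta b}\le\sqrt{\frac4{11\pi\beta}}
\int_0^1\frac{R^{3/2}\dd r}{(r(1-r))^{1/4}}\ .
$$
The first factor is below $0.37$. By concavity,
$R^{3/2}\le r^{3/4}+\frac34\delta^2r^{-1/4}(1-r)$, so the integral is at
most $B(\frac32,\frac34)+\frac32\delta^2\le0.959+0.034<1$.\qed

\medskip
Now define $J_l(z)=(z-1)A_l(z-2)$ and $m_l(z)=J_l(z)/A_l(z-1)$. The
recursion for $A_l$ gives
\begin{equation}\label{rec}
m_0=z\ ,\quad m_lm_{l-1}=z^2-l^2\ ,\qquad
J_0=1\ ,\quad J_1=1-\frac1z\ ,\quad J_l=\frac{z-l}{z+l-1}J_{l-2}\ .
\end{equation}

\begin{lm}\label{symbol}
For all $l\ge0$ and $\tau>0$,
$$
\rho_l(\tau):=\frac1\tau\im\Big[m_l(z)-\frac{2m_l(z)q_l(z)}{\beta b}
-2\beta^{1+i\tau}J_l(z)\Big]\ge\frac35\ .
$$
\end{lm}

\noindent{\bf Proof:} Sums over $j$ run through $l-1,l-3,\dots,1-l$. By
\eqref{rec}, $m_l=z-\sum c_j/(z-j)$. Here $c_j=c_{-j}>0$, since the zeros
and poles interlace. Thus the first term of $\rho_l$ is
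$$
\Gamma_l:=\frac{\im m_l}\tau=1+\sum\frac{c_j}{(3-j)^2+T}\ .
$$
The values of $c_j$, listed by increasing $j\ge0$, are
$$
\begin{array}{c|c|c|c|c|c}
l=1&l=2&l=3&l=4&l=5&l=6\\ \hline
\rule{0pt}{12pt}1&\frac32&\frac94,\ \frac{15}8&\frac{45}{16},\ \frac{35}{16}&
\frac{225}{64},\ \frac{105}{32},\ \frac{315}{128}&
\frac{525}{128},\ \frac{945}{256},\ \frac{693}{256}
\end{array}
$$

\noindent{\em Step 1: $l\le4$.} Expanding the integrand of $q_l$ in
powers of $R$, we get
$$
\frac{2m_lq_l}{\beta b}=\Psi(z)-\delta^z\Psi(-z)\ ,\qquad
\Psi(z)=\frac2{\beta b}-\sum\frac{D_j}{z-j}\ ,
$$
with the following coefficients, whose sum is $l(l+1)/b^2$:
$$
\begin{array}{ll}
l=1:&D_0=2/b^2\ ,\\
l=2:&(D_{-1},D_1)=6(1,\delta)/b^3\ ,\\
l=3:&(D_{-2},D_2)=15(1,\delta^2)/b^4\ ,\quad D_0=3(8\delta-1-\delta^2)/b^4\ ,\\
l=4:&(D_{-3},D_3)=35(1,\delta^3)/b^5\ ,\quad
(D_{-1},D_1)=15(5\delta-1-\delta^2)(1,\delta)/b^5\ .
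\end{array}
$$
Hence $\rho_l\ge\Gamma_l-\Sigma_l-E_l-\Pi_l$, where
$$
\Sigma_l=\sum\frac{D_j}{(3-j)^2+T}\ ,\qquad
E_l=\frac{|\im(\delta^z\Psi(-z))|}\tau\ ,\qquad
\Pi_l=\frac{2\im(\beta^{1+i\tau}J_l)}\tau\ .
$$
Since $\delta^3\le0.0034$ and $\delta^3\ln(1/\delta)\le0.0065$,
$$
E_l\le0.014+\sum|D_j|\,\frac{0.0065(3+j)+0.0034}{(3+j)^2+T}\ .
$$
Thus $E_0,E_1\le0.02$, $E_2\le0.04$, $E_3\le0.022+0.15/(1+T)$ and
$E_4\le0.02+0.37/T$. We shall use repeatedly that, by the Schwarz
inequality,
\begin{equation}\label{cs}
\frac B{p'+T}-\frac A{p+T}\le\frac{(\sqrt B-\sqrt A)^2}{p'-p}
\qquad\text{for }0\le p<p'\ .
\end{equation}

Let $l\le2$. If $\tau\ge19$, then $\rho_l\ge1-6/T-0.04-2/\tau>0.8$. If
$\tau\le19$, then $\tau\ln(1/\beta)\le\pi$. Since $J_l$ lies in the
first quadrant, $\Pi_l\le2\beta\im J_l/\tau$, which equals $0$,
$2\beta/(9+T)$ and $6\beta/(16+T)$ for $l=0,1,2$. So $\rho_0\ge0.98$ and
$\rho_1\ge0.98-3/9$. Also
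$\Sigma_2\le6(1+4\delta)b^{-3}/(16+T)\le6b/(16+T)$, so that
$$
\rho_2\ge0.96+\frac{1.5}{4+T}-\frac{10.5}{16+T}\ge0.96-0.34\ .
$$

Let $l=3$. Then $\Sigma_3\le0.2/(1+T)+12/(25+T)$. This is clear if
$D_0\le0$; otherwise $\delta>1/8$, and $\frac{25}9D_0+D_{-2}\le12$.
Moreover,
$$
\Pi_3\le\frac{2|J_3|}\tau=2\sqrt{\frac{4+T}{(9+T)(25+T)}}
\le\frac17\Big(1-\frac5{9+T}\Big)+\frac7{25+T}\ .
$$
We merge the positive fractions by Jensen's inequality, and apply
\eqref{cs}:
$$
\rho_3\ge0.835+\frac{1.525}{1+T}+\frac{2.96}{9+T}-\frac{17.125}{25+T}
\ge0.835+\frac{4.48}{6.3+T}-\frac{17.125}{25+T}\ge0.835-0.22\ .
$$

Let $l=4$. As $D_{\pm1}\le0$, we have $\Sigma_4\le0.06/T+20/(36+T)$,
while
$$
\Pi_4\le\frac{2(1+T)}{\sqrt{T(16+T)(36+T)}}
\le\frac19\Big(1+\frac1{16T}\Big)+\frac9{36+T}\ .
$$
In the same way,
$$
\rho_4\ge0.86+\frac{1.75}T+\frac{2.81}{4+T}+\frac{2.81}{16+T}-\frac{26.82}{36+T}
\ge0.86+\frac{7.37}{7.7+T}-\frac{26.82}{36+T}\ge0.86-0.22\ .
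$$

\noindent{\em Step 2: $l\ge5$.} Let $\vartheta_l=\pi/2-\arg m_l$. By
\eqref{rec},
$$
\vartheta_l+\vartheta_{l+1}=\arctan\frac{6\tau}{(l+1)^2-9+T}\le\frac\pi6\ .
$$
The middle expression decreases with $l$, so
$\vartheta_{l+2}\le\vartheta_l$. Up to positive factors, the $m_l$ with
$l$ even are the partial products of
$\tan(\pi z/2)=i\coth(\pi\tau/2)$. Hence $\vartheta_l\to0$ for $l$ even,
and then also for $l$ odd. It follows that $0\le\vartheta_l\le\pi/6$, so
\begin{equation}\label{high}
\rho_l\ge\Gamma_l\Big(1-\frac2{\sqrt3}\cdot\frac{2|q_l|}{\beta b}\Big)
-\frac{2|J_l|}\tau\ .
\end{equation}
By \eqref{rec} again, $|m_{l+2}|\ge|m_l|$ and $|J_{l+2}|\le|J_l|$. In
particular $\Gamma_{l+2}\ge\Gamma_l$, and it suffices to bound
$\Gamma_l$ and $J_l$ for $l=5,6$. Jensen's inequality gives
$$
\Gamma_5\ge1+\frac{15}{16+T}\ ,\qquad
\Gamma_6-\frac1T\ge1+\frac{20}{20+T}\ge1+\frac{15}{16+T}\ .
$$
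Next,
$$
\frac{2|J_5|}\tau=\frac{2(4+T)}{\sqrt{(9+T)(25+T)(49+T)}}\le0.17\ ,
$$
because $T^3-55.5\,T^2+783\,T\ge0$. A comparison of factors shows that
$|J_6/J_5|^2\le(1+T)^2/(T(4+T))\le1+1/(4T)$, so
$2|J_6|/\tau\le0.17+0.03/T$.

By Lemma \ref{qbound}, the bracket in \eqref{high} is at least
$\max(0.572,\,1-2.5/|z|)$. The terms in $1/T$ for $l$ even therefore
have a positive sum, and it remains to see that
$$
\Big(1+\frac{15}{16+T}\Big)\max\Big(0.572,\,1-\frac{2.5}{|z|}\Big)\ge0.77\ .
$$
For $T\le27$, the first entry of the maximum suffices. For $T\ge27$,
that is $|z|\ge6$, the second suffices: the polynomial
$0.23|z|^3-2.5|z|^2+16.61|z|-55$ is increasing, and is positive at
$|z|=6$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{diss}:} The Hessian of $\varphi_h$
is $\frac12\int U(n,v\cdot n)\,n\otimes n\dd n$, which commutes with
translations of $h$. Since $\Lambda$ annihilates affine functions and
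$\mathcal H$ is translation invariant, we may take $w=0$. Both sides
are then continuous, rotation invariant quadratic forms on
$\mathcal H$. By density and orthogonality, we may assume that
$h=h_0(|v|)Y$, where $h_0\in C_c^\infty(0,\infty)$ and $Y$ is a real
spherical harmonic of degree $l$ with $\int Y^2\dd n=1$.

The function $H(s)=\int|v|^sYh\dd v$ is entire, and decays rapidly in
vertical strips. For $p>0$ we have $U=U_0(p)Y(n)$, with $U_0$ bounded
and of bounded support, and
$$
\widetilde U(s):=\int_0^\infty p^{s-2}U_0(p)\dd p
=\frac{A_l(s)H(s)}{2s(s-1)}\qquad\text{for }\re s>1\ .
$$
By Parseval's identity for the Mellin transform,
$$
\varphi_h(v)=\frac1{2\pi i}\int_{\re s=3/2}\widetilde U(3-s)\,
\frac{A_l(s)}{2s(s-1)}\,|v|^sY\dd s\ .
$$
Therefore, by \eqref{mult},
$$
\int\Lambda\varphi_h(v,0)h(v)\dd v=\frac1{2\pi i}\int_{\re s=3/2}
\widetilde U(3-s)\,\frac{\lambda_l(s)A_l(s)H(s+1)}{2s(s-1)}\dd s\ .
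$$
Move the contour to $\re s=1$. This produces a principal value, plus
half of the residue $\frac18\lambda_l(1)A_l(1)A_l(2)H(2)^2$ at $s=1$.
The residue vanishes for $l=0$ because $h$ has zero energy, for $l=1$
because momentum is conserved, and for $l\ge3$ because
$A_l(1)A_l(2)=0$. For $l=2$ it is not positive, since $A_2(1)$ and
$A_2(2)$ are positive and
$\lambda_2(1)\le\sqrt{(1+\delta^2)/2}+\frac4{15}-1<0$.

At $s=1+i\tau$, the integrand is
$|\widetilde U(2+i\tau)|^2\lambda_l(s)m_l(s+2)/(i\tau)$, whose real part
is $-\rho_l(|\tau|)|\widetilde U(2+i\tau)|^2$. By Lemma \ref{symbol} and
Plancherel's theorem, the principal value is at most
$-\frac35\int_0^\infty p\,U_0^2\dd p$. This is the asserted bound.\qed

\section{Decay of anisotropy}

We first extend \eqref{haff} to all moments.

\begin{lm}\label{mom}
$M_k(t)\le C_kt^{-k}$ for all $k,t>0$, where $C_k$ depends only on $k$
and $e$.
\end{lm}

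\noindent{\bf Proof:} We may take $k>2$. Since energy does not increase
in a collision, $\Lambda|\cdot|^k(v,0)<0$ for $v\ne0$. By continuity and
homogeneity, we obtain the Povzner inequality
$$
\Lambda|\cdot|^k\le-c(|v|^{k+1}+|w|^{k+1})+C(|v|^k|w|+|v||w|^k)\ .
$$
With \eqref{haff}, this gives $M_k'\le-cM_k^{1+1/k}+CM_k/t$. With new
constants, $(t^CM_k^{-1/k})'\ge ct^C$, which we integrate.\qed

\medskip
To use Theorem \ref{diss}, we need bounds in the opposite direction,
with good constants. They come from the next lemma. For $x,y\ge0$ and a
unit vector $n$, let
$$
\omega(x,y)=\int_{S^2}|xn+y\sigma|\dd\sigma=\max(x,y)+\frac{\min(x,y)^2}{3\max(x,y)}\ .
$$

\begin{lm}\label{point}
Let $\beta_0=0.85$. Then
\begin{equation}\label{p1}
\Lambda|\cdot|(v,w)\ge-0.36\,(|v||w|-v\cdot w)\ .
\end{equation}
Moreover, if $\ell(v)=v\cdot n-p$ with $|n|=1$, then
\begin{equation}\label{p2}
2\beta_0\,\Lambda|\ell|(v,w)\ge\big(\beta_0|u|-|\ell(v)|-|\ell(w)|\big)_+^2
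-4\big(\ell(v)\ell(w)\big)_-\ .
\end{equation}
\end{lm}

\noindent{\bf Proof:} The mean of a convex function $\varphi$ over a
sphere is convex in the center and increasing in the radius. So by
\eqref{sigma},
\begin{equation}\label{cvx}
\int[\varphi(v')+\varphi(w')]\dd\sigma\ge
2\int\varphi\Big(\frac{v+w+\beta_0|u|\sigma}2\Big)\dd\sigma\ .
\end{equation}
For \eqref{p1}, normalize $|u|=1$, and put $x=|v+w|$ and $y=|v|+|w|$.
Then $y^2-x^2=2(|v||w|-v\cdot w)\in[0,1]$, and we must show that
$$
y-\omega(x,\beta_0)\le0.18\,(y^2-x^2)\ .
$$
If $x\ge2$, the left side is at most
$(y^2-x^2)(\frac12-\frac13\beta_0^2)/x$, which suffices. If $x\le2$, then
$y-0.18y^2$ increases up to $y=\sqrt{1+x^2}$, and we need only show that
$F(x)=\sqrt{1+x^2}-\omega(x,\beta_0)\le0.18$. For $x\le\beta_0$, the
bound $\sqrt{1+x^2}\le3\beta_0/4+(1+x^2)/(3\beta_0)$ gives
$F\le1/(3\beta_0)-\beta_0/4<0.18$. For $x\ge\beta_0$, we have
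$x^2F'=\beta_0^2/3-r^2/(1+r)<0$, where $r=x/\sqrt{1+x^2}>0.64$.

For \eqref{p2}, put $r=\beta_0|u|$, $x=|\ell(v)+\ell(w)|$ and
$y=|\ell(v)|+|\ell(w)|$, so that $y^2-x^2=4(\ell(v)\ell(w))_-$. The
variable $\sigma\cdot n$ is uniform on $[-1,1]$. If $r\ge x$, then
\eqref{cvx} bounds the left side of \eqref{p2} below by
$r^2+x^2-2ry=(r-y)^2-(y^2-x^2)$. If $r<x$, the bound is
$2r(x-y)\ge-(y^2-x^2)$.\qed

\begin{lm}\label{lower}
Let $\nu_n(t,p)=\int|w\cdot n-p|f(t,w)\dd w$. There is $t_1\ge1$ such
that for all $t\ge t_1$ and all $n$, $p$, $v$,
$$
tM_1(t)\ge5.55\ ,\qquad t\,\nu_n(t,p)\ge2.27\ ,\qquad t\,\nu_f(t,v)\ge4\ .
$$
\end{lm}

\noindent{\bf Proof:} Apply \eqref{p1} with the origin moved to $v$.
Since $f$ has zero mean,
$$
\partial_t\nu_f\ge-0.18\,(\nu_f^2-|v|^2)\ ,\qquad \nu_f\ge|v|\ .
$$
Let $2c=\inf_v\nu_f(1,v)>0$. Comparing with the solutions of this
Riccati equation, we find $t_*$ such that
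$$
\nu_f(t,v)\ge|v|\coth\big(0.18|v|(t+t_*)\big)\qquad
\text{for }|v|\le c,\ t\ge1\ .
$$
For $|v|>c$, the same holds up to an error that is exponentially small
in $t$, uniformly in $v$. Taking $v=0$ gives $M_1\ge1/(0.18(t+t_*))$,
and hence the first bound. Since $r\coth r$ is convex and increasing,
Jensen's inequality then gives
$$
\liminf_{t\to\infty}\ t\iint|v-w|f(v)f(w)\dd v\dd w\ge\frac{\coth1}{0.18}>7.29\ .
$$
Now integrate \eqref{p2}. The integral of $4(\ell(v)\ell(w))_-$ is
$8\langle f,\ell_+\rangle\langle f,\ell_-\rangle\le2\nu_n^2$. By Jensen's
inequality once more, $X=t\nu_n$ satisfies
$$
t\,\partial_tX\ge X+\frac{(6.19-2X)_+^2-2X^2}{3.4}
$$
for large $t$, uniformly in $n$ and $p$. The right side exceeds $0.03$
for $0\le X\le2.27$, which proves the second bound. The third follows
from $\nu_f(t,v)=2\int\nu_n(t,v\cdot n)\dd n$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{iso}:} The function $h=f-\bar f$
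belongs to $\mathcal H$, because averaging over rotations does not
change the energy. The spherical averages of $\varphi_h$ vanish, so
$\varphi_h$ is orthogonal to all radial functions. Hence
$$
\frac12\frac{\rm d}{{\rm d}t}\|h\|^2
=\langle Q(f,f)-Q(\bar f,\bar f),\varphi_h\rangle
=\iint\Lambda\varphi_h(v,w)\,h(v)\,\frac{f(w)+\bar f(w)}2\dd v\dd w\ .
$$
By symmetry, $\int|p-w\cdot n|\bar f\dd w\ge\int|w\cdot n|\bar f\dd w=M_1/2$.
Theorem \ref{diss} and Lemma \ref{lower} now give, for $t\ge t_1$,
$$
\frac{\rm d}{{\rm d}t}\|h\|^2\le-\frac35\cdot\frac{2.27+2.775}t\,\|h\|^2
\le-\frac{3.02}t\,\|h\|^2\ .
$$
Since $\|g-\bar g\|^2=t^3\|h\|^2$, the theorem follows.\qed

\medskip
Applied to the solution $(1+t)^3G((1+t)v)$, Theorem \ref{iso} shows that
{\em $G$ is radial}. Likewise, \eqref{haff} shows that
$\int|v|G\dd v\le\sqrt2/(\beta\delta)$.

\section{Convergence to the cooling state}

We call a function of $t$ {\em small} if it is $O(t^{-\theta})$ as
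$t\to\infty$, for some $\theta>0$ that depends only on $e$. Let $d$ be
the distance dual to the bounded Lipschitz functions. Truncating and
mollifying the test function, and using Lemma \ref{mom}, we see from
Theorem \ref{iso} that $d(g,\bar g)$ is small. By the same lemma,
smallness extends to test functions that grow polynomially together with
their gradients.

For $a>0$ and a density $f$, define
$$
\varphi_a(v)=\Big(1-\frac a{|v|}\Big)_+=\int_{S^2}\one_{|v\cdot n|>a}\dd n\ ,
\qquad P_f(a)=\langle f,\varphi_a\rangle\ .
$$
The function $P_f=P_{\bar f}$ is convex, decreasing and $C^1$ on
$(0,\infty)$, with $P_f(0)=1$. A radial test function
$\chi$ can be written as
\begin{equation}\label{taylor}
\chi(|v|)=\chi(0)+\int_0^\infty(x\chi)''(x)\,\varphi_x(v)\dd x\ .
\end{equation}
Let $\bar\Lambda\varphi(x,y)$ be the average of $\Lambda\varphi(v,w)$
over $|v|=x$, $|w|=y$. The next lemma is proved in the appendix.

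\begin{lm}\label{kernel}
For $a,y>0$, the measure $\partial_x^2[x\bar\Lambda\varphi_a(x,y)]$
consists of an atom of mass $-\omega(a,y)$ at $x=a$, and a density
$K(a,x,y)$ with $|K|\le C_0\one_{a\le x+y}$. The negative part $K_-$
vanishes unless $a<x<4a/3$, and
$$
\int_0^\infty K_-(a,x,y)\,x\dd x\le0.53\,\delta^{3/2}\,a\,y\ .
$$
\end{lm}

Thus, for radial densities $f_1$ and $f_2$, with $s=(f_1+f_2)/2$ and
$D=P_{f_1}-P_{f_2}$, \eqref{taylor} gives
\begin{equation}\label{lin}
\langle Q(f_1,f_1)-Q(f_2,f_2),\varphi_a\rangle
=-\nu_s(a)D(a)+\iint K(a,x,|w|)D(x)s(w)\dd x\dd w\ .
\end{equation}
If $K$ were nonnegative, this would be a comparison principle. We shall
use the fact that $K_-$ is of order $\delta^{3/2}$, while the cooling
rate is of order $\delta$. First we need some information on the
marginals $g_n$ of $g$, and on the effect of anisotropy on $P_g$.

\begin{lm}\label{marg}
Uniformly in $n$ and $t\ge t_1$, the marginal $g_n$ is the sum of a
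nonnegative function with bounded total variation and one with mass
$O(t^{-4})$. In particular,
\begin{equation}\label{slow}
1-P_g(a)\le C(a+t^{-4})\ .
\end{equation}
Moreover, for each $k$,
$\sup_a(1+a)^k|\langle Q(g,g)-Q(\bar g,\bar g),\varphi_a\rangle|$ is small.
\end{lm}

\noindent{\bf Proof:} Let $E_r=\exp(-\int_r^t\nu_f)$. By Duhamel's
formula,
$$
f(t)=E_{t_1}f(t_1)+\int_{t_1}^tE_r\,Q^+(f,f)(r)\dd r\ .
$$
By Lemma \ref{lower}, $E_r\le(r/t)^4$ and $|\nabla E_r|\le t(r/t)^4\le r$.
By \eqref{sigma}, $Q^+$ is an average of uniform measures of mass $|u|$
on spheres of diameter $\beta|u|$. Each of these has marginal density
$1/\beta$ on an interval. After multiplication by $E_r$, its marginal has
total variation at most $C(1+r|u|)$. By \eqref{haff}, the marginal of the
integral term has total variation at most $Ct$. Rescaling gives the first
assertion.

We have three bounds on
$|\langle Q(g,g)-Q(\bar g,\bar g),\varphi_a\rangle|$. It is at most
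$C_k(1+a)^{-2k}$, by Lemma \ref{mom}. It is at most $1+1/a$ times a small
quantity, since $|\nabla\varphi_a|\le1/a$ and $d(g,\bar g)$ is small.
Finally, it is at most $C(a+t^{-4})^{1/2}$ for $a\le1$. To see this, test
against $1-\varphi_a$; the gain terms have bounded marginals, and the loss
terms are controlled by \eqref{slow} and the Schwarz inequality. The last
two bounds give smallness uniformly in $a$, and we take the geometric
mean with the first.\qed

\begin{prop}\label{weak}
The quantity $\sup_a|P_{g(t)}(a)-P_G(a)|$ is small.
\end{prop}

\noindent{\bf Proof:} Fix large numbers $t_0$ and $L$. Define $A(t)$ and
$B(t)$ for $t\ge t_0$ by $A(t_0)=Lt_0$, $B(t_0)=t_0/L$ and
$$
A'=1+\frac25\cdot\frac\Delta B\ ,\qquad
B'=1-\frac25\min\Big(\frac14,\frac\Delta B\Big)\ ,\qquad \Delta=A-B\ .
$$
Then $B\le t\le A$, $B'\ge0.9$ and $\Delta'/\Delta\le\frac89B'/B$. Hence
\begin{equation}\label{gap}
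\frac\Delta B\le2L^{17/9}\Big(\frac{t_0}t\Big)^{1/9}\qquad\text{for }t\ge3t_0\ .
\end{equation}
Fix $k\ge3C_0+2$, put $W(a)=(1+Ba)^{-k}$, and define
$$
D^+(a)=P_f(a)-P_G(Ba)\ ,\qquad D^-(a)=P_G(Aa)-P_f(a)\ ,\qquad
\eps(t)=\sup_{a\ge0}\frac{\max(D^+,D^-)}W\ .
$$
We claim that there are $C_1,\theta>0$, depending only on $e$, such that
\begin{equation}\label{gron}
\eps'\le\frac{C_1\eps+Ct_0^{-\theta}}B\qquad\text{for almost every }t\ge t_0\ .
\end{equation}

By Lemma \ref{mom}, $\eps$ is locally Lipschitz, and $D^\pm/W$ vanishes at
$a=0$ and at infinity. Consider a time at which $\eps$ is positive and
differentiable. The supremum is attained at some $a>0$, by $D=D^+$ or
$D=D^-$, and $\eps'=\partial_t(D/W)(a)$. The function $H=\eps W-D$ is
nonnegative, $H(a)=H'(a)=0$, and
\begin{equation}\label{H}
H(x)\le P_G(Bx)-P_G(Ax)+2\eps W(x)\ .
\end{equation}
Use \eqref{lin} for the pair formed by $\bar f$ and $B^3G(B\,\cdot)$ if
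$D=D^+$, or by $A^3G(A\,\cdot)$ and $\bar f$ if $D=D^-$. Recall that
$t^3G(t\,\cdot)$ solves \eqref{eq}, and that $\nu_s(a)\ge a$. With Lemma
\ref{marg}, we obtain
\begin{equation}\label{touch}
\partial_tD(a)\le\eps\Big(\iint|K|\,W(x)s(w)-aW(a)\Big)
+\iint K_-H(x)s(w)-\mathcal M^\pm+\frac{Ct_0^{-\theta}}BW(a)\ ,
\end{equation}
where $\mathcal M^+=(1-B')\,a|P_G'(Ba)|$ and
$\mathcal M^-=(A'-1)\,a|P_G'(Aa)|$.

For the first term, note that
$$
\int|K|W\dd x\le\frac{C_0}{(k-1)B}\big(1+B(a-|w|)_+\big)^{1-k}\ .
$$
If $kB|w|\le1+Ba$, this is at most $(a+1/B)W(a)$, by the choice of $k$.
By Lemma \ref{mom}, the remaining $w$ have $s$-measure at most
$C_kW(a)$. So the first term is at most $C_k\eps W(a)/B$.

For the second term, Lemma \ref{kernel} and \eqref{haff} give
\begin{equation}\label{neg}
\iint K_-(a,x,|w|)\,x\,s(w)\dd x\dd w\le
\frac{0.53\sqrt{2\delta}}\beta\cdot\frac aB\le\frac25\cdot\frac aB\ .
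\end{equation}
We need to bound $H(x)$ for $a<x<4a/3$. Suppose that $D=D^+$. Since
$P_f$ is convex, while $P_G$ and $W$ decrease,
$$
H(x)\le(x-a)|P_f'(a)|\le\frac x4\big(B|P_G'(Ba)|+\eps|W'(a)|\big)\ .
$$
Together with \eqref{H} and the convexity of $P_G$, this gives
$$
H(x)\le xB|P_G'(Ba)|\min\Big(\frac14,\frac\Delta B\Big)+k\eps W(a)\ .
$$
Suppose instead that $D=D^-$. Then $P_f(x)\le P_f(a)\le P_G(Aa)$, and
together with \eqref{H},
$$
H(x)\le P_G(\max(Aa,Bx))-P_G(Ax)+2\eps W(a)
\le x\Delta|P_G'(Aa)|+2\eps W(a)\ .
$$
In both cases, \eqref{neg} and the equations for $A$ and $B$ bound the
second term of \eqref{touch} by $\mathcal M^\pm+k\eps W(a)/B$. Since
$|\partial_tW|\le kW/B$, this proves \eqref{gron}.

Next we estimate $\eps(t_0)$, using the variable $\alpha=t_0a$. By
\eqref{haff} and convexity, \eqref{slow}, and Lemma \ref{mom}, both
$P=P_{g(t_0)}$ and $P=P_G$ satisfy
$$
P(\alpha)\le\max(1-c\alpha,\tfrac12)\ ,\qquad
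P(\alpha)\ge1-C(\alpha+t_0^{-4})\ ,\qquad P(\alpha)\le C_j\alpha^{-j}
$$
for every $j$. For $P_G$ the term $t_0^{-4}$ is absent. When $L$ is large,
the first two bounds give $D^+\le0$ for $\alpha\le L/(2C)$, and
$D^-\le Ct_0^{-4}$ for $\alpha\le1/(2C)$. Using the third bound elsewhere,
we get $\eps(t_0)\le C_jL^{-j}+Ct_0^{-4}$ for all $j\ge k$.

Finally, $\alpha|P_G'(\alpha)|\le1$ by convexity, so that
$\sup|P_{g(t)}-P_G|\le\Delta/B+\eps$. By \eqref{gap} and \eqref{gron},
this is at most
$$
2L^{17/9}\Big(\frac{t_0}t\Big)^{1/9}
+C_j\big(L^{-j}+t_0^{-4}+t_0^{-\theta}\big)\Big(\frac{Lt}{t_0}\Big)^{2C_1}\ ,
$$
with constants independent of $L$ and $t_0$. Take $t_0=t^{1-\eta}$ and
$L=t^{\eta/34}$. The first term is $2t^{-\eta/18}$. The second is small
if $j$ is large enough and $\eta>0$ is close enough to zero.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} By Proposition \ref{weak},
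\eqref{taylor} and mollification, $d(\bar g,G)$ is small. Hence so is
$d(g,G)$. From \eqref{resc} and Lemma \ref{lower}, for $t\ge t_1$,
\begin{equation}\label{l1}
t\frac{\rm d}{{\rm d}t}\|g-G\|_{L^1}+4\|g-G\|_{L^1}\le
\|Q^+(g,g-G)\|_{L^1}+\|Q^+(g-G,G)\|_{L^1}+\|(\nu_g-\nu_G)G\|_{L^1}\ ,
\end{equation}
where the bilinear gain term is
$$
\langle Q^+(F,g),\chi\rangle=\int_{S^2}\!\iint2|v\cdot n-p|\,
\chi\big(v-\beta(v\cdot n-p)n\big)F(v)\,g_n(p)\dd p\dd v\dd n\ .
$$
The last term of \eqref{l1} is small because $d(g,G)$ is. The first term
on the right is at most $C\sup_n\int(1+|p|)|g_n-G_n|\dd p$. Mollifying at
scale $\eta<1$ and using Lemma \ref{marg}, we get
$$
\|g_n-G_n\|_{L^1}\le C\big(\eta+t^{-4}+d(g,G)/\eta\big)\ .
$$
With $\eta=d(g,G)^{1/2}$ and Lemma \ref{mom}, this shows that the first
term is small. For the second, the operator $Q^+(\cdot,G)$ has the kernel
$$
\frac1{\pi\beta^2|v'-v|}\,G_n\Big(v\cdot n+\frac{|v'-v|}\beta\Big)\ ,
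\qquad n=\frac{v'-v}{|v'-v|}\ ,
$$
where $G_n$ is a Schwartz function independent of $n$. This kernel and its
gradient in $v$ have $L^1({\rm d}v')$ norms that grow at most
polynomially in $v$. So the second term is small as well.

Integrating \eqref{l1}, we conclude that $\|g-G\|_{L^1}$ is small. The
weights are recovered from Lemma \ref{mom} by the Schwarz inequality. If
$\widetilde G$ is any cooling state, we apply this result to the solution
$(1+t)^3\widetilde G((1+t)v)$, and find that $\widetilde G=G$.\qed

\section*{Appendix: The kinematics of isotropic collisions}
\setcounter{equation}{0}\setcounter{subsection}{0}
\def\theequation{A.\arabic{equation}}
\def\thesubsection{A.\arabic{subsection}}

We compute the kernel $K$ explicitly, and then prove Lemma \ref{kernel}.

\subsection{The kernel}

If $v$ and $w$ are uniformly distributed on spheres of radii $x$ and $y$,
then $p=v\cdot n$ and $q=w\cdot n$ are uniform on $[-x,x]$ and $[-y,y]$.
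The speed $R=|v'|$ is given by $R^2=x^2-p^2+(\delta p+\beta q)^2$. Hence,
for radial $\varphi$,
\begin{gather*}
xy\,\bar\Lambda\varphi=I(x,y)+I(y,x)-xy\,\omega(x,y)\,[\varphi(x)+\varphi(y)]\ ,\\
I(x,y)=\frac12\int_{-x}^x\int_{-y}^y|p-q|\,\varphi(R)\dd q\dd p\ .
\end{gather*}
Both first derivatives of $I$ are single integrals:
\begin{align*}
\partial_yI&=\int_{-x}^x|y-p|\,\varphi(R)\big|_{q=y}\dd p\ ,\\
\beta\,\partial_xI&=x\int_{-x}^x\sgn(y-p)\,\varphi(R)\big|_{q=y}\dd p
-\frac1\beta\int_{\delta x-\beta y}^{\delta x+\beta y}\sgn(x-s)\,s\,\varphi(|s|)\dd s\ .
\end{align*}
For the second formula, use $(\partial_p+\partial_q)R^2=2\beta(q-p)$ to
integrate the term containing $\varphi'$ along the diagonals.

Since $\varphi_a=a\int_a^\infty r^{-2}\one_{(r,\infty)}\dd r$, we take
$\varphi=\one_{(r,\infty)}$. Put $\mu^2=\beta/b$ and
$$
\begin{array}{lll}
r_\pm=|\delta x\pm\beta y|\ ,&\zeta^2=y^2+(x^2-r^2)/\mu^2\ ,&S_1^2=x^2+\mu^2y^2\ ,\\
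s_\pm=|\beta x\pm\delta y|\ ,&\xi^2=x^2+(y^2-r^2)/\mu^2\ ,&S_2^2=y^2+\mu^2x^2\ .
\end{array}
$$
When $q=y$, the condition $R>r$ reads $|b(y-p)-y|<\zeta$, and $R=r_\pm$ at
$p=\pm x$. So the integrals above are elementary, and are absolutely
continuous in $x$ and $y$. Note that
$\partial_x^2(xy\omega)=2\min(x,y)$, and define
$$
k_1(r)=\partial_x^2[I(x,y)]-2\min(x,y)\one_{r<x}\ ,\qquad
k_2(r)=\partial_x^2[I(y,x)]-2\min(x,y)\one_{r<y}\ .
$$
Differentiating, with $\partial_x\zeta=x/(\mu^2\zeta)$ and
$\partial_x\xi=x/\xi$, we find
\begin{align*}
k_1&=w_1\one_{(r_-,r_+)}+2\Big(1+\frac1{\beta^2}\Big)x\,\one_{(x,r_+)}
+\frac{2\delta^2y}{\beta b}\one_{(r_+,x)}
+h_1\one_{(\max(x,r_+),S_1)}\one_{\delta y<bx}\ ,\\
k_2&=w_2\one_{(s_-,s_+)}+2\Big(\frac2{b^2}-1\Big)x\,\one_{(s_+,y)}
+2y\,\one_{(y,s_+)}+h_2\one_{(\max(y,s_+),S_2)}\one_{\delta x<by}\ .
\end{align*}
Here an interval with reversed endpoints is empty, and
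\begin{align*}
w_1&=\frac1{\beta^2}\Big(\mu^2\zeta+\frac{x^2}\zeta-(1+\beta^2)x+\delta^2\mu^2y\Big)\ ,
&h_1&=\frac2{\beta^2}\Big(\mu^2\zeta+\frac{x^2}\zeta\Big)\ ,\\
w_2&=\frac{(x+\xi)^2}{b^2\xi}-x-y\ ,
&h_2&=\frac2{b^2}\Big(\xi+\frac{x^2}\xi\Big)\ .
\end{align*}
The derivatives that fall on $\varphi_a(x)$ in the loss term produce the
atom in Lemma \ref{kernel}, and one further term. Altogether,
\begin{equation}\label{K}
K=\frac ay\,\Theta\ ,\qquad
\Theta=\int_a^\infty\frac{k_1+k_2}{r^2}\dd r-c\,\one_{a<x}\ ,\qquad
c=\frac{2y}x\,\partial_x\omega\ .
\end{equation}
Thus $c=4/3$ if $x<y$, and $c=2y/x-2y^3/(3x^3)$ if $x>y$. The quantity
$\Theta$ is homogeneous of degree zero.

The only terms in $k_1$ and $k_2$ that may be negative are $w_1$ and
$w_2$. As $r$ runs through $(r_-,r_+)$, $\zeta$ decreases from
$bx+\delta y$ to $|bx-\delta y|$. As $r$ runs through $(s_-,s_+)$, $\xi$
decreases from $by+\delta x$ to $|by-\delta x|$. Put
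$\eta_1=\mu^2(bx+\delta y-\zeta)$ and $\eta_2=\mu^2(by+\delta x-\xi)$. On
these intervals,
\begin{gather}
w_1=\frac{\delta^2}{\beta^2}(\beta y-\delta x-\eta_1)+\frac{(x-\beta\zeta)^2}{\beta^2\zeta}\ ,
\qquad w_2=\beta x-\delta y-\eta_2+\frac{(x-\delta\xi)^2}{b^2\xi}\ ,\label{w}\\
0\le\eta_1\le\min\Big(2\delta y,\frac{r^2-r_-^2}{2bx}\Big)\ ,\qquad
0\le\eta_2\le\min\Big(2\delta x,\frac{r^2-s_-^2}{2by}\Big)\ .\label{eta}
\end{gather}
In particular,
\begin{equation}\label{inteta}
\int_{r_-}^{r_+}\frac{\eta_1}{r^2}\dd r\le\frac{2\min(\delta x,\beta y)^2}{bx\,r_+}\ ,\qquad
\int_{s_-}^{s_+}\frac{\eta_2}{r^2}\dd r\le\frac{2\min(\beta x,\delta y)^2}{by\,s_+}\ .
\end{equation}

We can now bound $|K|$. Clearly $K=0$ for $a>x+y$. By \eqref{eta},
$\eta_1,\eta_2\le2r$. Also
$$
x-\beta\zeta=\delta(\delta x-\beta y)+b\eta_1\ ,\qquad
x-\delta\xi=b(\beta x-\delta y)+\delta\eta_2/\mu^2\ .
$$
So $|w_1|$ and $h_1$ are at most $C(r+r^2/\zeta)$ where they occur, and
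$|w_2|$ and $h_2$ are at most $C(r+r^2/\xi)$. There, $r$, $\zeta$ and
$\xi$ range over intervals of length at most $3y$. Moreover
${\rm d}r/\zeta=\mu^2|{\rm d}\zeta|/r$, and similarly for $\xi$. These
terms therefore contribute at most $Cy/a$ to $|\Theta|$, and so do the
remaining ones. Hence $|K|\le C_0$.

\subsection{Positivity for $x<y$}

Normalize $y=1$, so that $x\le s_+\le r_+\le1$. We show that
$\Theta\ge0$.

Suppose first that $a\ge x$. Since $\mu^2\zeta+x^2/\zeta\ge2\beta x$, we
have $k_1\ge4x$ on $(x,r_+)$. By \eqref{w} and \eqref{eta},
$w_2\ge-\delta$. So the integrand in \eqref{K} is nonnegative unless
$4x<\delta$ and $a<s_+$. In that case $a<5\delta/4<r_+/2$ and
$s_+-s_-=2\beta x$, whence
$$
\Theta\ge\frac{2x}a-\frac{2\beta x\delta}{a\,s_+}\ge0\ .
$$

Now let $a<x$, and put $j=(1-x)/r_+\ge1-x$. By \eqref{inteta}, the terms
$c$, $\eta_1$ and $\eta_2$ subtract at most $4/3+\delta$ from $\Theta$.
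The term of $k_1$ supported on $(x,r_+)$ adds $2(\beta+1/\beta)j\ge4j$.

If $\beta x<\delta$, the term $\beta x-\delta=-s_-$ in $w_2$ subtracts at
most $1$. Since then $4j>3$, we get $\Theta>0$.

If $\beta x\ge\delta$, there is no other negative term. Keeping only
$x^2/\zeta$ in $h_1$ and $x^2/\xi$ in $h_2$, we obtain the contributions
$$
\frac{2x^2(bx-\delta)}{\beta(bx^2+\beta)r_+}
=(1-j)\Big(\frac1\beta-\frac{1-x^2}{bx^2+\beta}\Big)\ge\frac{1-j}\beta-j
$$
and
$$
\frac{2\mu^2x^3}{b^2(1+\mu^2x^2)}\ge\frac{\beta x^3}{b^2}\ge0.6\,(1-3j)\ .
$$
Since $1+\delta\le1/\beta\le1.2$, the three positive contributions add up
to at least $1.6+\delta$. Again $\Theta>0$.

\subsection{The negative part for $x>y$}

Normalize $x=1$, so that $y\le r_+\le s_+\le1$. For $a\ge1$ it is clear
that $\Theta\ge0$, so let $a<1$. Put $S=S_2$ if $\delta<by$, and $S=s_+$
otherwise. By \eqref{w} and \eqref{eta}, $w_2\ge\beta-3\delta>0$. Also
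$w_2+2y$ and $h_2$ are at least $4/b^2-1>2$. Thus
\begin{equation}\label{k2}
k_2\ge0\ \text{ everywhere},\qquad k_2\ge2y\ \text{ on }(y,S),\qquad
k_2\ge2\ \text{ on }(\max(y,s_-),S)\ .
\end{equation}
The term $h_1$ can be integrated exactly:
\begin{align*}
\int_1^{S_1}\frac{h_1}{r^2}\dd r-c
&=\frac{2\mu}{\beta^2}\Big(\mu y-\arctan\mu y+\frac{\mu y}{1+\mu^2y^2}\Big)-2y+\frac{2y^3}3\\
&=\frac{2\delta^2y}{\beta b}-2\int_0^ys^2\Big(\frac2{(b+\beta s^2)^2}-1\Big)\dd s
\ \ge\ 2\delta^2y-N\ ,
\end{align*}
where $N=\min(2y^3/3,\,y/6)\le y^2/3$. Here we used
$b+\beta s^2\ge1+s^2$, and $s^2(2(1+s^2)^{-2}-1)\le1/12$, which follows
from $(5s^2-1)^2\ge0$.

Suppose that $y\le0.3$ and $a<r_+$. By \eqref{w} and \eqref{inteta},
$w_1$ subtracts at most $2\delta^2y/(\beta^2r_+)\le0.07\,y/r_+$ from
$\Theta$. Since $r_+\le s_+/2$, $k_2$ adds at least $y/r_+$. Hence
$\Theta>0$.

If $y>0.3$, then $w_1\ge0$, because $\beta y-\delta-2\delta y>0$. So in
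all remaining cases $k_1\ge0$ on $(a,1)$, and
\begin{equation}\label{last}
\Theta\ge2\delta^2y-N+\int_a^\infty\frac{k_2}{r^2}\dd r\ .
\end{equation}
This is nonnegative if $y\le\delta$, so we may assume that
$S=\sqrt{y^2+\mu^2}$. We have $s_-\le\mu$, and
$$
\frac1y-\frac1S\ge1-\frac1{\sqrt{1+\mu^2}}\ge\frac1{12}\ ,\qquad
\frac1\mu-\frac1S\ge1-\frac1{\sqrt{1+y^2}}\ge\min\Big(\frac{y^2}3,\frac1{12}\Big)=\frac N{2y}\ .
$$
By \eqref{k2} and \eqref{last}, it follows that $\Theta\ge0$ for
$a\le\max(y,s_-)$. For larger $a$,
$$
\Theta\ge-N+2\Big(\frac1a-\frac1S\Big)_+\ .
$$
Thus $\Theta<0$ forces $1-a/S<y^2/6$, and hence $S^2<a^2+y^2/2$.

Restoring the variable $x$, we have shown that $K_-\le2ay^2/(3x^3)$, and
that $K_-$ vanishes unless $a<x<x_*$, where $\mu^2x_*^2=a^2-y^2/2$. In
particular $x_*<4a/3$. With $\ell=\ln(1/\mu)\le1.01\,\delta$, we conclude
that
$$
\int K_-\,x\dd x\le\frac{2y^2}3\Big(\ell-\frac{y^2}{4a^2}\Big)_+
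\le\frac8{9\sqrt3}\,\ell^{3/2}\,a\,y\le0.53\,\delta^{3/2}\,a\,y\ .
$$
This completes the proof of Lemma \ref{kernel}.\qed

\begin{thebibliography}{99}\small

\bibitem{ABCLT} R. Alonso, V. Bagland, J. A. Ca\~nizo, B. Lods, S. Throm,
One-dimensional inelastic Boltzmann equation: stability and uniqueness of
self-similar $L^1$-profiles for moderately hard potentials,
arXiv:2408.04069.

\bibitem{BM} E. Ben-Naim, J. Machta, Stationary states and energy cascades
in inelastic gases, {\em Phys. Rev. Lett.} 94 (2005).

\bibitem{Bi} Z. W. Birnbaum, On random variables with comparable
peakedness, {\em Ann. Math. Statist.} 19 (1948).

\bibitem{BiCT} M. Bisi, J. A. Carrillo, G. Toscani, Decay rates in
probability metrics towards homogeneous cooling states for the inelastic
Maxwell model, {\em J. Stat. Phys.} 124 (2006).

\bibitem{BC} A. V. Bobylev, C. Cercignani, Self-similar asymptotics for the
Boltzmann equation with inelastic and elastic interactions,
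{\em J. Stat. Phys.} 110 (2003).

\bibitem{BCT} A. V. Bobylev, C. Cercignani, G. Toscani, Proof of an
asymptotic property of self-similar solutions of the Boltzmann equation for
granular materials, {\em J. Stat. Phys.} 111 (2003).

\bibitem{BGP} A. V. Bobylev, I. M. Gamba, V. Panferov, Moment inequalities
and high-energy tails for Boltzmann equations with inelastic interactions,
{\em J. Stat. Phys.} 116 (2004).

\bibitem{CCC} E. A. Carlen, J. A. Carrillo, M. C. Carvalho, Strong
convergence towards homogeneous cooling states for dissipative Maxwell
models, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009),
1675--1700.

\bibitem{CGT} E. A. Carlen, E. Gabetta, G. Toscani, Propagation of
smoothness and the rate of exponential convergence to equilibrium for a
spatially homogeneous Maxwellian gas, {\em Comm. Math. Phys.} 199 (1999).

\bibitem{EB} M. H. Ernst, R. Brito, Scaling solutions of inelastic
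Boltzmann equations with over-populated high energy tails,
{\em J. Stat. Phys.} 109 (2002).

\bibitem{FM} P. C. Fife, J. B. McLeod, The approach of solutions of
nonlinear diffusion equations to travelling front solutions,
{\em Arch. Rational Mech. Anal.} 65 (1977).

\bibitem{FPTT} G. Furioli, A. Pulvirenti, E. Terraneo, G. Toscani,
Convergence to self-similarity for the Boltzmann equation for strongly
inelastic Maxwell molecules, {\em Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 27 (2010).

\bibitem{L} L. Lorch, Alternative proof of a sharpened form of Bernstein's
inequality for Legendre polynomials, {\em Applicable Anal.} 14 (1983).

\bibitem{MMR} S. Mischler, C. Mouhot, M. Rodriguez Ricard, Cooling process
for inelastic Boltzmann equations for hard spheres, Part I: The Cauchy
problem, {\em J. Stat. Phys.} 124 (2006); arXiv:math/0607535.

\bibitem{MM2} S. Mischler, C. Mouhot, Cooling process for inelastic
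Boltzmann equations for hard spheres, Part II: Self-similar solutions and
tail behavior, {\em J. Stat. Phys.} 124 (2006); arXiv:math/0607536.

\bibitem{MM3} S. Mischler, C. Mouhot, Stability, convergence to
self-similarity and elastic limit for the Boltzmann equation for inelastic
hard spheres, {\em Comm. Math. Phys.} 288 (2009), 431--502.

\bibitem{SR} G. J. Sz\'ekely, M. L. Rizzo, Energy statistics: a class of
statistics based on distances, {\em J. Statist. Plann. Inference} 143
(2013).

\bibitem{V} J. L. V\'azquez, Symmetrization and mass comparison for
degenerate nonlinear parabolic and related elliptic equations,
{\em Adv. Nonlinear Stud.} 5 (2005).

\end{thebibliography}
\end{document}
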